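# The Dirichlet problem on domains with analytic corners and o-minimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider second order elliptic equations with analytic coefficients on bounded domains in $\mathbb R^n$ with analytic corners. These include all polyhedra and all domains bounded by transversal analytic hypersurfaces. We show that near a corner the solutions of the Dirichlet problem are described by a version with parameters of Ilyashenko's quasianalytic class, and that this class generates an o-minimal structure. Hence the solutions are definable in one o-minimal structure, in every dimension, for all angles, and uniformly in compact analytic families. The same follows for the Riemann maps of families of curvilinear polygons.

## Introduction

The Riemann map of a plane domain comes from its Green function, hence from a Dirichlet problem. Kaiser proved in [11] that the Riemann map of a bounded simply connected semianalytic domain is definable in an o-minimal structure if the angles at the singular boundary points are irrational multiples of $\pi$. In [12] he proved the corresponding result for harmonic functions. The proofs have two ingredients. Repeated reflection at the boundary arcs places the function in the quasianalytic class of Ilyashenko [10]. By Kaiser, Rolin and Speissegger [13], the members of this class without logarithmic terms generate an o-minimal structure.

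These results concern a single domain in the plane. The question is whether potential theory is tame in every dimension.

In space neither ingredient is available. Harmonic functions cannot be reflected at a curved surface by a pointwise formula. Moreover, the angle along an edge usually varies, for example where two ellipsoids meet. It then passes through rational and irrational multiples of $\pi$, so no arithmetic hypothesis can be imposed.

We treat domains with *analytic corners*. Locally they are analytically diffeomorphic to cones whose singularities are of the same kind (Definition 1.1). For any analytic functions $g_1,\dots,g_m$ on $\mathbb R^n$, the set $\{g_1>c_1,\dots,g_m>c_m\}$ has analytic corners for almost all $c\in\mathbb R^m$.

**Theorem A.** *There is an o-minimal structure $\mathbb R_{\mathcal D}$ with the following property. Let $\Omega\subset\mathbb R^n$ be a bounded domain with analytic corners. Let $\mathcal L$ be a second order elliptic operator with coefficients analytic on $\overline\Omega$, let $f$ be analytic on $\overline\Omega$, and let $g$ be analytic near $\partial\Omega$. Then every weak solution of*
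$$\mathcal Lu=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega$$
*is definable in $\mathbb R_{\mathcal D}$. If $\Omega,\mathcal L,f,g$ depend analytically on a parameter in a compact box, then all these solutions form a definable family.*

To our knowledge no general result of this kind was known at singular boundary points for $n\ge3$. As applications, the nodal sets and critical sets of eigenfunctions have finite topology up to the boundary, uniformly in families. Also, the Riemann map of a curvilinear polygon is definable as a function of the point *and of the polygon*, with varying angles.

The proof has two parts. We introduce *Dulac functions* $T(X,q)$ with values in a Banach space. They depend on a large variable $X$, the logarithm of the inverse distance to a corner, and on a parameter $q$, such as the position along an edge. They extend holomorphically to quadratic domains, and their asymptotic expansions have exponents that vary with $q$.

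**Theorem B.** *The operator which rescales a solution at a corner by the factor $e^{-X}$ is a Dulac function.*

**Theorem C.** *The Dulac functions generate an o-minimal structure $\mathbb R_{\mathcal D}$ expanding $\mathbb R_{\mathrm{an},\exp}$.*

For Theorem B we replace reflection by solving the equation along a complex contour. For Theorem C we join a nonstandard solution of a system of equations to a standard curve of solutions. We do this one scale at a time and apply the Phragmén–Lindelöf principle on the curve.

Asymptotic expansions at corners go back to Kondratiev [15]; see [6, 17] for polyhedra and Costabel and Dauge [5] for edges with varying angle. They do not exclude flat oscillating terms, and so do not give o-minimality. Our complex contours follow Agmon and Nirenberg [1] and Simon's exterior scaling [20]. We obtain analytic dependence on parameters by Angenent's trick [2].

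Hardy fields containing Ilyashenko's class with logarithms were constructed in [9], using the continuation results of [14]; the notes [21] list the o-minimality of that class as open. Expansions with varying exponents are central to Mourtada's work on hyperbolic polycycles [18]. The preprint [19] announces uniform bounds for limit cycles by means of expansions on nested complex domains. We do not use these results. Our use of valuations follows Wilkie [22] and van den Dries and Lewenberg [8].

We do not treat cusps, or families in which the domain degenerates. So Theorem A covers generic semianalytic domains, but not all of them.

Section 1 introduces analytic corners. We prove Theorem B in Section 2, Theorem C in Section 3, and Theorem A and its applications in Section 4.

**Notation.** "Analytic" means real analytic. A function is analytic on a compact set if it is analytic on a neighbourhood. Banach spaces are real and are complexified when needed. An elliptic operator is $\mathcal L=\sum a_{ij}\partial_i\partial_j+\sum b_i\partial_i+c$ with real coefficients and $(a_{ij})$ positive definite. Weak solutions lie in $H^1$.

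## Preliminaries

**a) O-minimal structures.** We refer to [7] for the general theory. We use the following criterion of Lion [16], which builds on Wilkie's theorem of the complement [23].

**Fact.** *For each $n$ let $\mathcal G_n$ be an algebra of analytic functions on $\mathbb R^n$ containing the polynomials. Suppose that the family is closed under affine substitutions, partial derivatives, and reciprocals of functions without zeros. If every $F\in\mathcal G_n^n$ has only finitely many regular zeros, then these functions generate an o-minimal structure.*

**b) Two facts from analysis.**

*Phragmén–Lindelöf.* Let $g$ be holomorphic on the right half plane, with $|g|\le M$ and $g(t)=O(e^{-Nt})$ for real $t\to\infty$. Then $|g(z)|\le Me^{-N\operatorname{Re}z}$.

*Newton's method.* Let $F=(F_1,\dots,F_r)$ be analytic in $n$ variables and let $J$ be an $r\times r$ minor of its Jacobian matrix. The variables not involved in $J$ are called *free*. Suppose that $|J(x)|\ge1/K$ with $K\ge2$, and that the first two derivatives of $F$ are bounded by $K$ on the ball of radius $1/K$ about $x$. There is $c=c(n)$ such that, if $|F(x)|\le K^{-3c}$, then $F$ has a zero with the same free coordinates within $K^c|F(x)|$ of $x$. It is the only one within $K^{-c}$. It depends continuously on $x$, and holomorphically in the complex case.

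**c) Nonstandard numbers.** Let ${}^*\mathbb R$ be a nonprincipal ultrapower of $\mathbb R$. We use transfer freely. We write $\operatorname{st}$ for the standard part in $[-\infty,\infty]$, $r\ll r'$ if $r/r'$ is infinitesimal, and $r\asymp r'$ if each is $O$ of the other. Constants such as $A,C,N,\epsilon$ are real. Paths are internal. A convex subring $\mathcal O\supset\mathbb R$ is a valuation ring, and $\mathfrak m$ denotes its maximal ideal.

A Tate algebra over a complete valued field is Noetherian and Jacobson, and its maximal ideals have residue fields of finite degree [4].

## 1. Domains with analytic corners

**Definition 1.1** (compare with [6]). Let $\Omega\subset\mathbb R^n$ be open and $z\in\overline\Omega$. We say that $\Omega$ has *depth* $0$ at $z$ if $z\in\Omega$. It has depth at most $k\ge1$ at $z$ if it has depth at most $k-1$, or if the following holds. An analytic chart centred at $z$ maps the germ of $\Omega$ to the germ of $\Gamma\times\mathbb R^{n-k}$, where $\Gamma\subset\mathbb R^k\setminus\{0\}$ is an open cone of depth at most $k-1$ at every point of $\overline\Gamma\setminus\{0\}$.

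We say that $\Omega$ has *analytic corners* if it has finite depth at every point of $\overline\Omega$. By induction such a set is subanalytic.

**Example 1.2.** The following have analytic corners.

a) Open Boolean combinations of half spaces. They need not be convex or Lipschitz.

b) Open Boolean combinations of analytic sets $\{g_i>0\}$ and $\{g_i<0\}$, if at each point the differentials of the vanishing $g_i$ are independent. Locally this is case a).

c) Sets $\{g>0\}$ where the critical points of $g$ on $\{g=0\}$ are nondegenerate, by the analytic Morse lemma.

**Definition 1.3.** Let $P$ be a compact box. An *analytic family* of domains is a family $\Omega_p=\Psi_p(\Omega)$, $p\in P$. Here $\Omega$ is bounded with analytic corners, $\Psi$ is analytic on $\overline\Omega\times P$, and each $\Psi_p$ is a diffeomorphism near $\overline\Omega$.

**Remark 1.4.** Let the $g_i$ in Example 1.2 b) depend analytically on $p$, and let the domains stay in a fixed ball. Then they form an analytic family near each $p_0$. Indeed, the differential $D(z)$ of $(\zeta,t)\mapsto(e^{t_i}g_i(z+\zeta,p_0))_i$ at $0$ is surjective for all $z$. By the implicit function theorem we can solve $e^{t_i}g_i(z+\zeta,p)=g_i(z,p_0)$ analytically, with $(\zeta,t)$ in the range of the transpose of $D(z)$. Put $\Psi_p(z)=z+\zeta$.

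## 2. Solutions at a corner and a quasianalytic class with parameters

**Definition 2.1.** An analytic germ $f(X,q)$ at $(+\infty,q_0)$, $q_0\in\mathbb R^l$, with values in a Banach space is a *Dulac germ* if the following hold.

**(D1)** For some $C$ it extends holomorphically, with $\|f\|\le|X|^C$, to
$$\mathcal U_C=\bigl\{|q-q_0|<1/C,\ \ \operatorname{Re}X>C\,(1+|X|^{1/2}+|X|\,|\operatorname{Im}q|)\bigr\}.$$

**(D2)** For every $N$ there are a real neighbourhood $Q$ of $q_0$ and an analytic function $f_N$ on $\mathbb R\times Q$ such that $f-f_N=O(e^{-NX})$ uniformly on $Q$, and
$$\pi(-\partial_X,q)f_N=0.$$
Here $\pi(\lambda,q)$ is a monic polynomial in $\lambda$ with coefficients analytic on $Q$. Its roots are real for $q\in Q$ and nonnegative for $q=q_0$.

A *Dulac function* is an analytic function on $[R,\infty)\times Q$, with $Q$ a compact box, whose germ at each $(+\infty,q_0)$, $q_0\in Q$, is a Dulac germ.

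For fixed $q$ the function $f_N$ is a sum of terms $X^je^{-\lambda X}$. The formulation (D2) allows the exponents $\lambda$ to cross as $q$ varies.

**Lemma 2.2.** *a) Partial derivatives of Dulac germs are Dulac germs.*

*b) After shrinking $Q$ we have $f_N=\sum_\nu e^{-\nu X}f_{N,\nu}$, where $\nu\ge0$ runs through the roots of $\pi(\cdot,q_0)$. Each $f_{N,\nu}$ solves an equation as in (D2) whose roots all vanish at $q_0$.*

Proof: a) Cauchy's estimate on polydiscs of radius $1/|X|$ gives (D1). On a smaller $Q$ the second derivatives of $g=f-f_N$ are $O(e^X)$. Landau's inequality gives $\partial g=O(e^{-(N/2-1)X})$, and $\partial f_N$ is annihilated by $\pi^2$.

b) Factor $\pi$ analytically according to its distinct roots at $q_0$. $\square$

We fix the setting for Theorem B. Let $n\ge3$. Let $K\subset\mathbb R^n\setminus\{0\}$ be an open cone which is invariant under translation by a linear subspace $Y$, and let $\Sigma=K\cap S^{n-1}$. Let $\mathcal L_p$ and $f_p$ be analytic near $(z,p)=(0,0)$, with $(a_{ij}(0,0))=I$.

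Let $B$ be a small ball about $0$ and put $\mathcal B=H^1(B)\oplus\mathbb R$. A *solution* is a function $u\in H^1(B)$ with $\mathcal L_pu=f_p$ in $K\cap B$ and $\chi u\in H^1_0(K\cap B)$ for all $\chi\in C_c^\infty(B)$.

For $q=(\eta,p)$ with $\eta\in Y$, let $|\cdot|_q$ be the Euclidean norm given by the inverse of the matrix $(a_{ij}(\eta,p))$. We set
$$V_q(s,\omega)=e^{-(n-2)s/2}\,u\bigl(\eta+e^{-s}\omega/|\omega|_q\bigr),\qquad\omega\in S^{n-1}.$$

Theorem B takes the following precise form.

**Theorem 2.3.** *There is a Dulac function $T(X,q)$, for $q$ in a box about $0$, with values in the bounded operators $\mathcal B\to H^1((0,2)\times S^{n-1})$, such that for every solution $u$ with parameter $p$*
$$T(X,q)(u,1)=V_q(X+\cdot,\cdot).$$

Proof: *Step 1: dependence on $q$.* Choose $\chi\in C_c^\infty(B)$ equal to $1$ near $0$, and put
$$\Theta_q(z)=z+\chi(z)\bigl(\eta+z\,|z|/|z|_q-z\bigr).$$
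For small real $q$ this is a bi-Lipschitz homeomorphism. It preserves $K$ and is the identity near $\partial B$. So $v=u\circ\Theta_q$ satisfies $v-u\in H^1_0(K\cap B)$. It solves a divergence form equation $\mathcal L^qv=f^q$ whose coefficients are holomorphic in $q$ with values in $L^\infty$. Since $B$ is small, $\mathcal L^q\colon H^1_0\to H^{-1}$ is invertible on $K\cap B$. Hence
$$v=u+(\mathcal L^q)^{-1}(f^q-\mathcal L^qu).\tag{1}$$
The right side is the value at $(u,1)$ of a bounded operator on $\mathcal B$ which is holomorphic in $q$.

*Step 2: the equation on the cylinder.* For large $s$ we have $V_q=e^{-(n-2)s/2}v(e^{-s}\omega)$. By Hardy's inequality $V_q$ lies in $H^1$ of a half cylinder. The principal part of $\mathcal L_p$ frozen at $\eta$ is the Laplacian of $|\cdot|_q$. So on $\Sigma$
$$\mathcal PV_q:=\partial_s^2V_q-A_qV_q+e^{-s}\mathcal QV_q=e^{-\beta s}\tilde f,\qquad\beta=\tfrac{n+2}2.\tag{2}$$
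Here $A_q=-\Delta_q+(n-2)^2/4$, and $\Delta_q$ is the Laplacian of a metric on $S^{n-1}$ depending analytically on $q$. The operator $\mathcal Q$ is of second order in $(s,\omega)$. Its coefficients and $\tilde f$ are analytic in $(e^{-s},\omega,q)$ near $e^{-s}=0$.

Fix $s_0$ large and a cutoff $\psi(s)$ which vanishes near $s\le s_0-1$ and equals $1$ for $s\ge s_0$. Then $W=\psi V_q$ lies in $H^1_0((s_0-1,\infty)\times\Sigma)$ and solves
$$\mathcal PW=\psi e^{-\beta s}\tilde f+[\mathcal P,\psi]V_q.\tag{3}$$
The last term is supported in $[s_0-1,s_0]$. By (1), the right side extends to a bounded linear function on $\mathcal B$, holomorphic in $q$.

*Step 3: proof of (D1).* Let $(X,q)\in\mathcal U_C$, with $q_0=0$ and $C$ large. Consider the broken line with vertices
$$s_0-1,\quad s_0,\quad s_0+X^{1/2},\quad X,$$
followed by the ray $X+\mathbb R_{\ge0}$. We parametrize the segments affinely by fixed intervals, and the ray with unit speed. We pose (3) in weak form along this contour, integrating with respect to $ds$. This gives a bilinear form on a fixed space $H^1_0$, holomorphic in $(X,q)$.

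Let $t$ be arc length and $e^{i\vartheta}$ the direction of the contour. For real $q$ and without $\mathcal Q$, the form evaluated at $(W,\overline W)$ is
$$\iint e^{-i\vartheta}|\partial_tW|^2+e^{i\vartheta}\Bigl(|\nabla_qW|^2+\tfrac{(n-2)^2}4|W|^2\Bigr)\,d\mathrm{vol}_q\,dt.$$
Complex $q$ and the operator $\mathcal Q$ change the coefficients by $O(|\operatorname{Im}q|+e^{-\operatorname{Re}s})$. On the last segment
$$\cos\vartheta\ge\tfrac C4\bigl(|X|^{-1/2}+|\operatorname{Im}q|\bigr),\qquad\operatorname{Re}s\ge\tfrac12|X|^{1/2}.$$
Everywhere else $\cos\vartheta\ge1/\sqrt2$ and $\operatorname{Re}s\ge s_0-1$. So for $s_0$ and $C$ large the real part of the form is at least a fixed multiple of
$$\iint\cos\vartheta\,\bigl(|\partial_tW|^2+|\nabla W|^2+|W|^2\bigr).$$
The right side of (3) is bounded in the dual norm, since $\int e^{-2\beta\operatorname{Re}s}dt/\cos\vartheta$ is bounded.

By the Lax–Milgram lemma there is a unique solution $W$. It is holomorphic in $(X,q)$ and uniformly bounded in this norm. Let $T(X,q)$ be its restriction to $X+(0,2)$, extended by zero outside $\Sigma$. On this piece $\cos\vartheta=1$, so $T$ is bounded. For real $(X,q)$ the contour is the real half line, and uniqueness gives $T(X,q)(u,1)=V_q(X+\cdot,\cdot)$.

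*Step 4: proof of (D2).* This is Kondratiev's argument with parameters. Fix a small real $q_0$. Let $W$ be the solution on the real half line and put $U=\psi W$. On the whole cylinder
$$(\partial_s^2-A_q)U=h:=-e^{-s}\mathcal QU+\psi e^{-\beta s}\tilde f+(\text{a term with compact support}).$$
By an exponential polynomial we mean a solution of an equation as in (D2) with positive roots. Suppose that
$$U=\psi U_N+e^{-Ns}R.\tag{4}$$
Here $U_N$ is an exponential polynomial with values in $H^1_0(\Sigma)$, and $R\in H^1_0(\mathbb R\times\Sigma)$. Both are bounded linear functions on $\mathcal B$, holomorphic in $q$ near $q_0$. This holds for $N=0$ with $U_0=0$.

Expand $\mathcal Q$ and $\tilde f$ in powers of $e^{-s}$. Then $h$ has the form (4) for every order $N'\le N+1$, with $H^{-1}$ in place of $H^1_0$ and with some polynomial $\pi_0$. The operator $A_{q_0}$ with Dirichlet conditions on $\Sigma$ has compact resolvent. So we can choose $N'\in(N+\frac12,N+1]$ which is neither a root of $\pi_0(\cdot,q_0)$ nor an eigenvalue of $A_{q_0}^{1/2}$.

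Let $\pi_1(\lambda,q)$ be the characteristic polynomial of $A_q^{1/2}$ on the spectral subspace of the eigenvalues below $N'$. It is holomorphic in $q$ near $q_0$. For real $q$ its roots are positive, since $A_q$ is self-adjoint.

The Laplace transform $\hat U(\lambda)=\int e^{\lambda s}U\,ds$ equals $(\lambda^2-A_q)^{-1}\hat h$ on the imaginary axis. So $\pi_0\pi_1\hat U$ extends holomorphically to the strip $0<\operatorname{Re}\lambda<N'$. For large $|\operatorname{Im}\lambda|$ the form of $A_q-\lambda^2$ is coercive for the norm $\|\nabla\cdot\|+|\lambda|\,\|\cdot\|$, uniformly in the strip. We can therefore move the line of integration to $\operatorname{Re}\lambda=N'$. The residues form an exponential polynomial annihilated by $\pi_0\pi_1$. By Plancherel's theorem the remainder lies in $e^{-N's}H^1_0$. This is (4) for $N'$, and (D2) follows by induction. $\square$

## 3. Dulac functions and o-minimality

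A *block* is a real function
$$\ell\bigl(g(q),f_1(X_1,q_1),\dots,f_m(X_m,q_m)\bigr),$$
where $\ell$ is a continuous multilinear form, $g$ is analytic on a compact box with values in a Banach space, and the $f_j$ are Dulac functions. We allow $m=0$. Blocks of germs are defined in the same way. Let $\mathbb R_{\mathcal D}$ be the expansion of the real field by $\exp$ and all blocks.

We first describe the curves on which we apply the Phragmén–Lindelöf principle. Write $\tau=t+i\theta$. Functions of $\tau$ are real on the real axis, and all estimates refer to $t\to\infty$.

**Definition 3.1.** We define *towers* $L_0,\dots,L_m$ and their *domains* by induction. We put $L_0=\tau$, and its domains are the half planes $t>R$.

A function is *small* if it is holomorphic on a domain of the tower, and if it and its first two derivatives are $O(e^{-ct})$ there for some $c>0$. A function is *regular* if it has the form
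$$c\exp\Bigl(\sum_j\alpha_jL_j+\varepsilon\Bigr),\qquad c\in\mathbb R^\times,\ \alpha_j\in\mathbb R,\ \varepsilon\text{ small}.$$
Its *level* is the largest $j$ with $\alpha_j\ne0$.

Let $L_m$ be regular for $L_0,\dots,L_{m-1}$, with $L_m/L_{m-1}\to+\infty$ on the real axis. Then $L_0,\dots,L_m$ is a tower. Its domains $D(\kappa,R)$, for $\kappa$ and then $R$ large, consist of the points $\tau$ with $t>R$ such that the segment $[t,\tau]$ lies in a fixed old domain and satisfies
$$|\arg L_m|+\kappa|\theta|/t^2<\pi/2.\tag{5}$$

**Lemma 3.2.** *On suitable domains of a tower the following hold.*

*a) We have $\operatorname{Re}L_j=o(\operatorname{Re}L_m)$ for $j<m$, and $\operatorname{Re}L_m\ge|L_m|^{3/4}$ if $m\ge1$. A regular function which is bounded on the real axis is a constant plus a small function.*

*b) Let $m\ge1$. Let $Z$ be regular, with $Z\to+\infty$ and $Z/L_m\to c\in\mathbb R$ on the real axis. Then $\operatorname{Re}Z=(c+o(1))\operatorname{Re}L_m$, and $|Z|^{1/2}+|Z|\,|\operatorname{Im}\varepsilon|=o(\operatorname{Re}Z)$ for every small $\varepsilon$.*

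*c) Let $g$ be holomorphic and $O(e^{C\operatorname{Re}L_m})$ on a domain, and $O(e^{-NL_m})$ on the real axis. For each $\delta>0$ we have $g,g',g''=O(e^{-(N-\delta)\operatorname{Re}L_m})$ on a smaller domain. If the real estimate holds for all $N$, then $g=0$.*

Proof: We use induction on $m$. The case $m=0$ is the Phragmén–Lindelöf principle together with Cauchy's estimate. Let $m\ge1$ and let $k$ be the level of $L_m$. On an old domain
$$L_m'=(\alpha+o(1))L_mL_k',\qquad\log|L_m|=(\alpha+o(1))\operatorname{Re}L_k,\qquad\alpha>0.$$
Inductively this gives, for $1\le j\le m$,
$$L_{j-1}'=o(L_j'),\qquad L_j=O(L_j'),\qquad|L_j'|+|L_j''|\le|L_j|^{1+o(1)}.\tag{6}$$
In particular $(1/L_j')'=o(1)$. So on vertical segments with $\theta=O(1/L_k'(t))$ we have $L_j'(\tau)=(1+o(1))L_j'(t)$ for $j\le k$. A positive regular function $Z$ of level $j\le k$ then satisfies
$$\arg Z=(\alpha_j+o(1))\,L_j'(t)\,\theta.\tag{7}$$
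For $Z=L_m$ this shows that $\theta=O(1/L_k'(t))$ on the new domains. For $m\ge2$, applying (7) to $L_{m-1}$ and $L_m/L_{m-1}$ gives $|\arg L_{m-1}|\le|\arg L_m|$. Hence the upper and lower boundaries of $D(\kappa,R)$ are given by equality in (5).

We prove b). A small function has imaginary part $O(|\theta|e^{-c't})$ for some $c'>0$. By (5) this is $o(\cos\arg L_m)$. Since $Z/L_m-c$ is small by induction, the first assertion follows. If $c>0$, then $\arg Z=\arg L_m+O(|\theta|e^{-c't})$. If $c=0$, then (7) for $Z$ and $L_m/Z$ gives $|\arg Z|\le|\arg L_m|$. In both cases
$$\cos\arg Z\ge|\theta|/t^2,$$
which dominates $|\operatorname{Im}\varepsilon|$. Where $|\arg Z|\ge1$, (7) gives $1/|\theta|=O(L_j'(t))$, with $j$ the level of $Z$. So $1/\cos\arg Z=O(\log^4|Z|)$. This proves b), and a) follows from it and (6).

For c), put $\Lambda=L_me^{-2\kappa/\tau}$. Its derivative has no zeros, and $|\arg\Lambda|>\pi/2$ on the upper and lower boundaries of $D(\kappa,R)$. So for large $R'$, the component of $\{|\arg\Lambda|<\pi/2,\ \operatorname{Re}\Lambda>R'\}$ containing the large reals is mapped properly, hence biholomorphically, onto a half plane. Apply the Phragmén–Lindelöf principle and Cauchy's estimate there to $ge^{-CL_m}$. Finally, $\operatorname{Re}\Lambda/\operatorname{Re}L_m$ is as close to $1$ as we wish on $D(\kappa',R'')$, if $\kappa'/\kappa$ is large. $\square$

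We now turn to nonstandard points.

**Definition 3.3.** A *frame* is a point $a\in{}^*\mathbb R^n$ some of whose coordinates are declared to be *arguments*. There are three kinds:

- *Dulac arguments*, which are positive infinite;
- *exponents*, which are infinite;
- *parameters*, which are finite.

The absolute values of the first two kinds are the *lengths*. The *monad* of $a$ consists of the points whose arguments have the same standard parts as those of $a$.

A *term* is a real polynomial in the coordinates, in the functions $e^{cx_i}$ with $x_i$ an exponent and $c\in\mathbb R$, and in blocks of germs. In these blocks the $X$-variables are Dulac arguments, the $q$-variables are parameters, and the germs are taken at the standard parts.

The *type* of the frame is the pair $(n_1,n_2)$. Here $n_1$ is the number of $\asymp$-classes of Dulac arguments, and $n_2$ is the dimension of the real span of the exponents modulo the finite numbers. Types are ordered lexicographically.

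Terms are analytic on the monad and are closed under partial derivatives. A convex ring $\mathcal O$ is *adapted* to the frame if it contains the coordinates and the exponentials of the lengths. Then all terms map $a+\mathfrak m^n$ into $\mathcal O$.

A *system* at $a$ is a tuple $F$ of $r$ terms with $F(a)=0$, together with an $r\times r$ minor $J$ of its Jacobian matrix with $J(a)\neq0$. We put $M=\{F=0,\ J\ne0\}$. For a free coordinate $x_i$, let $D_iG$ be the minor of the Jacobian matrix of $(F,G)$ obtained by bordering $J$ with the column $i$. The vector fields $D_i$ map terms to terms and span the tangent spaces of $M$. The letter $D$ stands for any composition of them, including the identity.

**Definition 3.4.** *Data* at $a$ consist of a system and a finite set $\mathcal H$ of terms which do not vanish at $a$. We require that $\mathcal H$ contains $J$ and, for each $i$, a term $x_i-c_i$ with $c_i\in\mathbb R$. Let $\Xi(x)$ be the maximum of $2$, of the $|H(x)|^{\pm1}$ for $H\in\mathcal H$, and of the exponentials of the lengths of $x$.

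A *selection* for the data consists of the following.

1. A tower and a standard curve $\gamma(\tau)$ in $M$, such that $H\circ\gamma$ extends to a regular function for each $H\in\mathcal H$. We require $m=0$ if there are no lengths. Otherwise the largest length of $\gamma$ must be $\asymp L_m$.
2. A path from $a$ to $\gamma(\tau^*)$, for some infinite real $\tau^*$. It lies in $M$ and in the monad, and no $H\in\mathcal H$ vanishes on it.

The selection is *faithful* if along the path each $H\in\mathcal H$ keeps its standard part, and keeps the property $|H|\gg\log\Xi$ whenever it has it at $a$.

**Proposition 3.5.** *Let a system at $a$ be given, and let $\mathcal O$ be adapted with $1/J(a)\in\mathcal O$. If $G$ is a term with $DG(a)\in\mathfrak m$ for all $D$, then $G$ vanishes on $M$ near $a$.*

**Proposition 3.6.** *All data have a faithful selection.*

Proposition 3.5 is the quasianalyticity that we need. We prove the two propositions together. The idea is to regard everything that varies more slowly than a given scale as a coefficient.

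**Construction 3.7** (coefficient fields).

a) Let $\mathcal O$ be adapted to a frame $s$. Choose terms $F^0$ with values in $\mathfrak m$ at $s$, and with a maximal minor which is a unit at $s$. Do this so that the number $d$ of free coordinates is minimal. Newton's method gives a zero $s^0\equiv s\bmod\mathfrak m$ with the same free coordinates. Let $M^0$ be the manifold of this system.

If $G(s^0)\in\mathfrak m$, then minimality gives $D_iG(s^0)\in\mathfrak m$ for all $i$. Suppose that Proposition 3.5 holds for this system. Then $G$ vanishes on $M^0$ near $s^0$. So the values of the terms at $s^0$ generate a subfield of $\mathcal O$. Its real closure $\mathbf k$ also lies in $\mathcal O$.

Each $h\in\mathbf k$ is a simple root of a polynomial whose coefficients are values of terms. So $h$ is the value at $s^0$ of an analytic germ on $M^0$, which we also denote by $h$. Every polynomial identity in $\mathbf k$ holds for these germs.

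We may adjoin finitely many elements of $\mathbf k$ as new coordinates, with these polynomials as new equations. This changes neither $d$ nor the germ of $M^0$. Data at such an extended point are called *data over* $\mathbf k$.

b) Let $L$ be the largest length of a frame $a$, and let $\mathcal O=\{r:\log^+|r|\ll L\}$. Let $s$ be a tuple in $\mathcal O$ containing the arguments of $a$. Call a frame with coordinates in $\mathcal O$ *slow* if the following hold:

- its first coordinates are congruent to $s$, and its lengths are $\ll L$;
- each of its Dulac arguments is $\asymp$ a Dulac argument of $a$;
- if no Dulac argument of $a$ is $\asymp L$, then its exponents lie in the span of the exponents of $a$ and the finite numbers.

Slow frames have smaller type than $a$. Suppose that Proposition 3.5 holds for them. Carry out a), but minimize $d$ over all slow frames. We can then alternately adjoin coordinates and declare new arguments, as long as the frame stays slow. The number $d$ remains minimal, so the conclusions of a) persist. In this case $\mathbf k$ denotes the union of all fields so obtained. Data over $\mathbf k$ have smaller type than $a$.

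For an infinitesimal $w>0$ we put $v(r)=\operatorname{st}(\log|r|/\log w)$, with $v(0)=\infty$.

**Lemma 3.8.** *Let data at $a$ be given, and let $b$ be the tuple of arguments of $a$. Let $w>0$ be infinitesimal with $\Xi(a)\ll w^{-A}$. Let $\mathbf k$ be a coefficient field with $v(\mathbf k^\times)=0$, and let $b^0$ be a subtuple of $s^0$ with $v(|b-b^0|)>0$. Assume one of the following.*

*(I) The field comes from 3.7 a), and $b^0$ is the tuple of arguments of $s^0$, of the same kinds as in $b$.*

*(II) The field comes from 3.7 b) for the frame $a$, and $w=e^{-L}$, where $L$ is now the entry of $b^0$, up to sign, that corresponds to the largest length of $a$.*

*Put $\alpha_H=v(H(a))$. Call the data resolved if $\log\Xi(a)\asymp\log(1/w)$ and if for each $H\in\mathcal H$ there is $h_H\in\mathbf k^\times$ with $v(H(a)-h_Hw^{\alpha_H})>\alpha_H$. Then the following hold.*

*a) Suppose that all data over $\mathbf k$ have selections, faithful ones in case (II). Then the given data have a selection. Moreover, a term $G$ with $v(DG(a))=\infty$ for all $D$ vanishes on $M$ near $a$.*

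*b) If the data are resolved and all data over $\mathbf k$ have faithful selections, then so do the given data.*

*c) In case (I) we have $d<\dim M$ in each of the following situations:*

- *$s^0=b^0$, and some $\alpha_H\ne0$;*
- *the data are resolved, $s^0$ consists of $b^0$ and the $h_H$, and $h_H=\pm1$ for some $H$ with $\alpha_H\ne0$.*

Proof: Fix $\epsilon>0$ smaller than all positive numbers among $v(|b-b^0|)$, the $|\alpha_H|$ and, for resolved data, the $v(H(a)-h_Hw^{\alpha_H})-\alpha_H$. Write points as $x=(b^0+y',y'')$, where $y''$ consists of the coordinates that are not arguments. We work in the region $y'=O(w^\epsilon)$, $y''=O(w^{-A})$.

*Step 1: truncation.* For every term $G$ and every $N$ we construct a polynomial $G^N$ in $y$ and in real powers of $w$, with coefficients in $\mathbf k$, such that in this region
$$G=G^N+O(w^N).\tag{8}$$

Terms are polynomial in $y''$. Their derivatives are $O(w^{-C})$, with $C$ independent of the order. So we can use Taylor's formula in $y'$. In case (I) the Taylor coefficients lie in $\mathbf k$, and we are done.

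In case (II), consider an argument $Z$ with $c=\operatorname{st}(Z/L)\ne0$. In the Taylor coefficients we replace $e^Z$ by $w^{-c}e^{Z-cL}$. Using Lemma 2.2, we replace a Dulac germ $f(Z,q)$ by
$$\sum_\nu w^{c\nu}\,e^{-\nu(Z-cL)}f_{N',\nu}(Z,q),\qquad N'\text{ large}.$$
The coefficients of $G^N$ are then values at $b^0$ of standard functions, which we call *coefficient functions*. They are analytic on the monad.

Their values lie in $\mathbf k$, and their restrictions to $M^0$ are the corresponding germs. To see this, consider the distinct roots $\lambda_i$ of the equation for $f_{N',\nu}$ at the value of $q$ in $b^0$. They are real, infinitesimal and in $\mathbf k$, and their multiplicities persist on $M^0$. So on $M^0$ the function $f_{N',\nu}$ is a sum of terms $Z^je^{-\lambda_iZ}g(q)$, with $g$ analytic and with coefficients rational in the $\lambda_i$. The numbers $\lambda_iZ$ and $Z-cL$ can be declared arguments of a slow frame.

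The proof of (8) works at other base points too. In case (II) it works at any point of the monad where the quotients of the lengths by $L$ have the same standard parts, with $w=e^{-L}$. There all coefficient functions are $O(w^{-\delta})$ for every $\delta>0$. In case (I) it works at any point of the monad, provided that $w$ is infinitesimal and $1/w$ exceeds a sufficiently high power of the exponentials of the lengths.

Let $\hat{\mathbf k}$ be the field of series $\sum h_\nu w^\nu$ with $h_\nu\in\mathbf k$, $\nu\in\mathbb R$, and finitely many terms below any bound. It is complete and real closed. The $G^N$ converge to an element $\hat G$ of the Tate algebra $\mathcal T=\hat{\mathbf k}\langle w^{-\epsilon}y',w^Ay''\rangle$.

*Step 2: replacing $a$ by a finite sum.* Evaluation at $a$, modulo the numbers with $v=\infty$, defines a prime ideal $\mathfrak P$ of $\mathcal T$. It contains $\hat F$ but not $\hat J$. Let $G$ be as in a); for the other assertions take $G=0$. We claim that there is $P\in\mathcal T\setminus\mathfrak P$ with
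$$P\cdot\widehat{DG}\in(\hat F)\quad\text{for all }D.\tag{9}$$
Choose a maximal ideal $\mathfrak M\supset\mathfrak P$ with $\hat J\notin\mathfrak M$. The completion of $\mathcal T/(\hat F)$ at $\mathfrak M$ is a power series ring in the free coordinates. All Taylor coefficients of $\hat G$ vanish there. So the $\widehat{DG}$ vanish in the localization at $\mathfrak M$. They generate a finitely generated ideal, and (9) follows.

Let $\alpha_P$ be the valuation of $P$ at $a$. Choose $N$ large compared with $A$, $\alpha_P$ and the constants $C$ belonging to $F$, $\mathcal H$ and $P$. Let $P^N$ be a truncation of $P$. Consider the open set $S$ defined by
$$|y'|<w^\epsilon,\quad|y''|<w^{-A},\quad|F^N|<w^{N-1},\quad|P^N|>w^{\alpha_P+1},$$
$$w^{\alpha_H+\epsilon}<|H^N|<w^{\alpha_H-\epsilon}\qquad(H\in\mathcal H).$$
For resolved data we add the conditions $|H^N-h_Hw^{\alpha_H}|<w^{\alpha_H+\epsilon}$.

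The set $S$ contains $a$. It is semialgebraic over the real closure of $\mathbf k(w^{\mathbb R})$. So the semialgebraic component of $a$ has a point over this field [3]. The field embeds into $\hat{\mathbf k}$, so finite sums are dense in it. Hence a semialgebraic path in $S$ joins $a$ to a point $\xi$ whose coordinates are finite sums $\sum\xi_\nu w^\nu$ with $\xi_\nu\in\mathbf k$.

Newton's method projects this path into $M$. The projected path starts at $a$, stays in the monad, and no $H$ vanishes on it. For resolved data, $H/(h_Hw^{\alpha_H})$ stays infinitely close to $1$ on it.

Write $H^N(\xi)=hw^\alpha+{}$higher powers, with $h\in\mathbf k^\times$. Then $\alpha\ne0$ if $\alpha_H\ne0$, and $(h,\alpha)=(h_H,\alpha_H)$ for resolved data. Newton's method in $\hat{\mathbf k}$ gives a zero $\hat x$ of $\hat F$ with the free coordinates of $\xi$ and with $v(\hat x-\xi)\ge N/2$. We have $P(\hat x)\neq0$. So by (9)
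$$\widehat{DG}(\hat x)=0\quad\text{for all }D.\tag{10}$$

*Step 3: proof of c).* Differentiation with respect to the free coordinates of $M^0$ gives derivations $\delta_1,\dots,\delta_d$ of $\mathbf k$. Extend them termwise to $\hat{\mathbf k}$, and put $\delta_0=w\,\partial/\partial w$. In case (I), $\hat G$ is the Taylor series of $G$, so these derivations satisfy the chain rule for all terms. Hence the $d+1$ vectors $\delta_i\hat x$ lie in the kernel of the Jacobian matrix of $\hat F$ at $\hat x$. This kernel has dimension $\dim M$.

If $d\ge\dim M$, there is $\delta=\sum c_i\delta_i$ with $\delta\hat x=0$, $c_i\in\hat{\mathbf k}$ and $\min v(c_i)=0$. Let $\bar c_i\in\mathbf k$ be the constant terms, and put $\bar\delta=\sum_{i\ge1}\bar c_i\delta_i$. The leading terms of $\delta\hat x=0$ and $\delta(\hat H(\hat x))=0$ give
$$\bar\delta b^0=0,\qquad\bar\delta h+\bar c_0\alpha h=0\quad(H\in\mathcal H).$$
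In both situations of c) this forces $\bar\delta s^0=0$ and $\bar c_0=0$. Then all $\bar c_i$ vanish, a contradiction.

*Step 4: the path and the curve.* Adjoin to $s^0$ the coefficients of $\xi$, $F^N$ and $H^N$, and the numbers $h$. In case (II) adjoin also the quotients by $L$ of the lengths of $b^0$ and of the numbers $h$. Take data over $\mathbf k$ which contain all nonzero coordinates, and call their size function $\Xi^0$. Choose a selection for these data, with curve $\sigma$.

By analytic continuation, identities between germs on $M^0$ hold along the path of this selection and along $\sigma$. So $\xi(s,w)$ is defined there. The sum $F^N(\xi)$ has only exponents $\ge N-1$, and $H^N(\xi)$ has the leading term $h(s)w^\alpha$.

In case (II) put $w=e^{-L(s)}$. By faithfulness $\log\Xi^0\ll L$ throughout, and (8) holds. In case (I) allow any infinitesimal $w\le\Xi^0(s)^{-C_0}$, with $C_0$ large. In both cases Newton's method gives a point $x(s,w)\in M$, continuous in $(s,w)$, with
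$$H(x(s,w))=h(s)\,w^\alpha\,(1+O(w^\delta))\qquad\text{for some }\delta>0.\tag{11}$$

In case (II), add $L\circ\sigma$ to the tower of $\sigma$ as a new top element $L_m$, so that $w=e^{-L_m}$. In case (I), keep the tower and put $w=e^{-C_1L_m}$ with $C_1$ large. Let $\gamma=x(\sigma,w)$. The projected path of Step 2, followed by $x(s,w)$, joins $a$ to $\gamma(\tau^*)$.

We show that $H\circ\gamma$ is regular. The coordinates of $\xi(\sigma,w)$ are holomorphic on a domain of the tower. Its arguments differ from those given by $\sigma$ by $O(|w|^{\epsilon/2})$. Along $\sigma$ the lengths are regular and $O(L_m)$, and the parameters are constants plus small functions. By Lemma 3.2 b) and (D1), the terms in question and their first two derivatives are holomorphic and $O(|w|^{-C})$ on the polydisc of radius $|w|^\epsilon$ about $\xi$. Here $C$ does not depend on $N$.

Lemma 3.2 c) carries the real estimates for $F(\xi)$ and $J(\xi)$ over to a complex domain. So Newton's method extends $\gamma$ holomorphically. By (11) and Lemma 3.2 c) again, $H\circ\gamma/(hw^\alpha)-1$ is small. Thus we have a selection.

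*Step 5: proof of b).* In case (I) we specify $w$ along the path. If $\Xi^0(s^0)$ is infinite, first increase $w$ to $\Xi^0(s^0)^{-C_0}$, and then keep $w=\Xi^0(s)^{-C_0}$. Otherwise $\Xi^0$ stays finite, and we keep $w$ constant. At the end, move $w$ monotonically to $e^{-C_1L_m(\tau^*)}$.

By (11) the standard parts are preserved in both cases, and $\log\Xi=O(\log(1/w))$ along the path. Suppose that $|H|\gg\log\Xi$ at $a$. If $\alpha<0$, this clearly persists. Otherwise $\alpha=0$ and $|h|\gg\log(1/w)$ at the start. In case (II) this persists because $h/L$ keeps its standard part. In case (I) it persists because $|h|\gg\log\Xi^0$ does. On the last piece we use that $|h|\gg L_m$: the regular function $h\circ\sigma$ is unbounded and dominates all lengths.

*Step 6: the vanishing in a).* In case (I) we now use another curve. We add $e^\tau L_m$ to the tower as a new top element, and let $w$ be the exponential of its negative. Step 4 applies to this choice as well. In both cases (8) then holds along $\sigma$ to every order.

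Let $N'$ be arbitrary, and let $\xi'$ be a long truncation of $\hat x$. By the Newton iteration, the coefficients of $\xi'$ are polynomials in coefficient functions, in the coefficients of $\xi$, and in the inverse of the leading coefficient of $J^N(\xi)$. So they continue analytically along the path and along $\sigma$. At $\sigma(\tau)$, for $\tau$ infinite, they are $O(w^{-\delta})$ for every $\delta>0$.

By (10), long truncations of $F$ and $DG$, evaluated at $\xi'$, have no terms of order below $N'$. These are identities in $\mathbf k$, so they persist along $\sigma$. Therefore $F(\xi')$ and $DG(\xi')$ are $O(w^{N'-1})$ on the curve. By the uniqueness in Newton's method $\gamma-\xi'=O(w^{N'-C})$, with $C$ independent of $N'$.

Hence $DG\circ\gamma=O(w^{N'})$ on the real axis for every $N'$. On a complex domain it is $O(|w|^{-C})$, as in Step 4. Lemma 3.2 c) gives $DG\circ\gamma=0$ for all $D$. So $G$ vanishes on $M$ near the curve. By analytic continuation along the path it vanishes near $a$. $\square$

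**Proof of Propositions 3.5 and 3.6:** We use induction on the type. For Proposition 3.5 we take $\mathcal H=\{J\}\cup\{x_i-c_i\}$, with $a_i-c_i$ not infinitesimal. Then $\Xi(a)\in\mathcal O$. Let $\mathcal O_0$ be the smallest convex ring containing $\mathbb R$ and the exponentials of the lengths.

*Case 1: $\Xi(a)\in\mathcal O_0$.* Suppose first that there are no lengths. Then $\operatorname{st}(a)$ is a point of $M$ at which no $H$ vanishes. Proposition 3.5 is the identity theorem at this point, and the constant curve gives a faithful selection.

Otherwise let $L$ be the largest length. Apply Construction 3.7 b) to the tuple consisting of the arguments of $a$ and the numbers $H(a)e^{\alpha_HL}$, where $\alpha_H=\operatorname{st}(-\log|H(a)|/L)$. The data are then resolved. By induction, data over $\mathbf k$ have faithful selections. Both propositions follow from Lemma 3.8 (II).

*Case 2: Proposition 3.5 for $\Xi(a)\notin\mathcal O_0$.* Put $w=1/\Xi(a)$, and let $b$ be the frame formed by the arguments of $a$. We construct convex rings $\mathcal O_0\subset\mathcal O_1\subset\cdots$ with $w\in\mathfrak m_j$. To each we attach a coefficient field $\mathbf k_j$ for $b$, with base point $b^j$, system $F^j$ and dimension $d_j$, such that all data over $\mathbf k_j$ have selections. For $j=0$ this is possible by Case 1.

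Given $j$, put $w'=|b-b^j|\in\mathfrak m_j$. If $w'\le w^\epsilon$ for some $\epsilon>0$, then Lemma 3.8 (I) proves the proposition.

Otherwise let $\mathcal O_{j+1}$ be the convex ring generated by $1/w'$. Then $w\in\mathfrak m_{j+1}$. Apply Lemma 3.8 (I) with $w'$ and $\mathbf k_j$. It gives Proposition 3.5 for the system $F^{j+1}$ at $b^{j+1}$, so that $\mathbf k_{j+1}$ is defined. It also gives selections for all data over $\mathbf k_{j+1}$.

The points $b$ and $b^j$ have the same free coordinates. So for some component $H$ of $F^j$, the quotient $H(b)/w'$ is a unit of $\mathcal O_j$. Then $H(b^{j+1})$ has valuation $1$ with respect to $w'$. Lemma 3.8 c) gives $d_j<d_{j+1}$. Since $d_j$ is bounded by the number of arguments, the process stops.

*Case 3: Proposition 3.6 for $\Xi(a)\notin\mathcal O_0$.* We use a second induction, on $\dim M$. We have $w:=1/\Xi(a)=|H_0(a)|^{\pm1}$ for some $H_0\in\mathcal H$. Let $\mathcal O=\{r:v(r)\ge0\}$. Let $s$ be the frame consisting of the arguments of $a$ and the numbers $H(a)w^{-\alpha_H}$.

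Proposition 3.5 is now known for this type, so Construction 3.7 a) applies. The data are resolved, and $h_{H_0}=\pm1$. By Lemma 3.8 c), $d<\dim M$. So data over $\mathbf k$ have faithful selections, and Lemma 3.8 b) finishes the proof. $\square$

We can now prove Theorem C.

**Theorem 3.9.** *The structure $\mathbb R_{\mathcal D}$ is o-minimal.*

Proof: Parametrize the interiors of the half lines and intervals on which the blocks are defined by affine functions of $t+\sqrt{1+t^2}$ and $t/\sqrt{1+t^2}$. The blocks become analytic functions on Euclidean spaces. Let $(\mathcal G_n)$ be generated by these functions, the polynomials, $\exp$ and $\sqrt{1+t^2}$, under the operations in Lion's criterion.

Suppose that some $F\in\mathcal G_n^n$ has infinitely many regular zeros. Then it has a regular zero in ${}^*\mathbb R^n\setminus\mathbb R^n$. Introduce a new coordinate and a new equation for each affine form, square root, reciprocal and argument that occurs. An $X$-variable or an argument of $\exp$ which is finite at this point is declared a parameter. We obtain a frame $a\notin\mathbb R^{n'}$ and a system at $a$ with $\dim M=0$.

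By Proposition 3.6, a path in $M$ joins $a$ to a standard curve in $M$. Both are constant, so $a$ is standard. This is a contradiction, and Lion's criterion applies. $\square$

## 4. The Dirichlet problem and o-minimality

From now on "definable" refers to $\mathbb R_{\mathcal D}$. Local solutions are understood as in Section 2, with $\Omega$ in place of $K$.

**Proposition 4.1.** *Let $\Omega$ have finite depth at $z_0$, let $\mathcal L_p,f_p$ be analytic near $(z_0,p_0)$, and let $B$ be a small neighbourhood of $z_0$. For $(z,p)$ near $(z_0,p_0)$ with $z\in\Omega$ there is a functional $\Phi(z,p)$ on $H^1(B)\oplus\mathbb R$ such that*
$$u(z)=\Phi(z,p)(u,1)$$
*for every solution $u$ in $B$ with parameter $p$. On each of finitely many definable pieces,*
$$\Phi=\varrho\cdot g(q_0)\,T_m(X_m,q_m)\cdots T_1(X_1,q_1).$$
*Here $g$ is analytic on a compact box, the $T_j$ are operator-valued Dulac functions, and $\varrho,X_j,q_j$ are definable functions of $(z,p)$.*

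Proof: Adding dummy variables, we may assume that $n\ge3$. Let $z_0=0$ and $p_0=0$. We use induction on the depth $k$.

Let $k=0$. Step 1 of the proof of Theorem 2.3, with $\Theta_q(z)=z+\chi(z)\eta$, gives an operator $E(\eta,p)$ holomorphic in $(\eta,p)$. Near $0$ it maps $(u,1)$ to $u(\cdot+\eta)$. Let $\varphi$ be a smooth function with integral $1$ and small support. Then
$$u(z)=\int\varphi(y)\,\bigl[E(z-y,p)(u,1)\bigr](y)\,dy.$$
Expanding $E$ in powers of $z-y$ shows that this functional is analytic in $(z,p)$.

Let $k\ge1$. After an analytic change of coordinates we are in the setting of Theorem 2.3, with $\operatorname{codim}Y=k$. Write $z=\eta+z'$ with $\eta\in Y$ and $z'\in Y^\perp$. Since $z\in K$, we have $z'\neq0$. Put $q=(\eta,p)$ and $\omega=z'/|z'|$, and define $X$ by $e^{-(X+1)}=|z'|_q$. Then
$$u(z)=e^{(n-2)(X+1)/2}\,V_q(X+1,\omega).$$
By (2), $V_q(X+\cdot,\cdot)$ solves a Dirichlet problem on $(0,2)\times\Sigma$. This problem is elliptic and depends analytically on the new parameter $(q,e^{-X/2})$ near $0$.

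The set $\mathbb R\times\Sigma$ is analytically diffeomorphic to $K$. So it has depth at most $k-1$ at each point $(1,\omega_0)$ with $\omega_0$ in the compact set $\overline\Sigma\cap Y^\perp$. Apply the inductive hypothesis at finitely many of these points, and compose with the Dulac function $(u,t)\mapsto(T(X,q)(u,t),t)$. $\square$

Theorem A takes the following precise form.

**Theorem 4.2.** *Let $(\Omega_p)_{p\in P}$ be an analytic family of domains. Let the coefficients of the elliptic operator $\mathcal L_p$ and the function $f_p$ be jointly analytic near the closures $\overline{\Omega_p}$. Let $g_p$ be jointly analytic near the boundaries. Then the weak solutions of $\mathcal L_pu=f_p$ in $\Omega_p$, $u=g_p$ on $\partial\Omega_p$, for all $p\in P$, form a definable family. In particular, if the solution $u_p$ exists and is unique for each $p$, then $(z,p)\mapsto u_p(z)$ is definable.*

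Proof: Pulling back by $\Psi_p$, we may assume that $\Omega_p=\Omega$. By compactness it suffices to work near one $p_0\in P$.

The operator $\mathcal L_p\colon H^1_0(\Omega)\to H^{-1}(\Omega)$ is Fredholm and analytic in $p$. By Lyapunov–Schmidt reduction, the solutions for $p$ near $p_0$ are the functions
$$u=u_0(p)+\sum_{j=1}^rc_ju_j(p).$$
Here the $u_j$ are analytic with values in $H^1(\Omega)$, and $c\in\mathbb R^r$ satisfies finitely many affine equations with coefficients analytic in $p$.

Apply Proposition 4.1 to $u$ near an interior point, and to $u-g_p$, extended by zero, near a boundary point. It expresses $u(z)$ piecewise through $c$, $g_p(z)$ and blocks with definable arguments. Finitely many such neighbourhoods cover $\overline\Omega$. $\square$

**Corollary 4.3.** *Let $(\Omega_p)_{p\in P}$ be an analytic family of domains and let $\lambda_0>0$. The Dirichlet eigenfunctions of the Laplacian on the $\Omega_p$ with eigenvalue at most $\lambda_0$ form a definable family. Their nodal sets and their critical sets fall into finitely many homeomorphism types. The number of connected components of these sets is uniformly bounded, and so is the number of isolated critical points.*

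Proof: Treat the eigenvalue as a further parameter, and apply the trivialization theorem [7, Chapter 9]. $\square$

Finally we return to the Riemann Mapping Theorem.

**Corollary 4.4.** *Let $\Omega_p=\Psi_p(\Omega)$, $p\in P$, be an analytic family of simply connected plane domains, and let $z_0\in\Omega$. Let $\varphi_p$ be the Riemann map of $\Omega_p$ onto the unit disc which vanishes at $\zeta_p=\Psi_p(z_0)$ and has positive derivative there. Then $(z,p)\mapsto\varphi_p(z)$ is definable.*

Proof: The Green function is $G_p(z,\zeta)=-\log|z-\zeta|+u(z)$, where $u$ is harmonic with boundary values $\log|z-\zeta|$. Regard $\zeta$ near $\zeta_p$ as a further parameter. By Theorem 4.2, $G_p(z,\zeta)$ is definable. At $\zeta=\zeta_p$ we have
$$e^{-G_p}=|\varphi_p(z)|,\qquad2\,\partial_\zeta G_p=\varphi_p'(\zeta_p)\,\frac{1-|\varphi_p(z)|^2}{\varphi_p(z)}.$$
These formulas determine the modulus and the argument of $\varphi_p(z)$. $\square$

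**Remark 4.5.** By Remark 1.4, the corollary applies to domains bounded by analytic curves which move analytically and meet transversally. Their angles may vary freely. Since the definability is uniform in $p$, Theorem 4.2 and Corollary 4.4 transfer to every real closed field carrying an elementary extension of $\mathbb R_{\mathcal D}$, with $p$ taken from that field. This gives a tame Riemann Mapping Theorem, and tame solutions of the Dirichlet problem, for domains which are not defined over $\mathbb R$.
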